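# Optimal sparsification of non-commutative resistance networks and of Cayley graphs on every finite group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Batson, Spielman and Srivastava proved that every resistance network on $n$ nodes has a reweighted subnetwork with $O(n/\varepsilon^2)$ edges and the same energy up to a factor $1\pm\varepsilon$. We prove two non-commutative counterparts.

First, the same bound holds for all of Rieffel's non-commutative resistance networks on $M_{n_1}\oplus\dots\oplus M_{n_r}$, with $n=\sum n_i$. It also holds without a trace: every KMS-symmetric quantum Markov generator on $M_n$ is spectrally approximated by one with $O(n/\varepsilon^2)$ jump operators. The previous general bound was quadratic in $n$.

Second, every weighted Cayley graph on every finite group $G$ has a spectral sparsifier with $O(\varepsilon^{-2}\log|G|)$ generators. This was known for abelian groups, while the best bound for general groups was $O(\varepsilon^{-2}\log^4|G|)$.

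Both bounds are optimal. They follow from a criterion that characterizes, up to absolute constants, which families of non-negative functions have sparsifiers of size $O(d/\varepsilon^2)$.

## 1. Introduction

Throughout, $0<\varepsilon<1$, $C$ is an absolute constant, $M_n=M_n(\mathbb C)$, and $\|\cdot\|_2$ is the Euclidean or Hilbert–Schmidt norm. For non-negative quadratic forms or positive operators, $F'\approx_\varepsilon F$ means
$$(1-\varepsilon)F\le F'\le(1+\varepsilon)F .$$

### 1.1 The problem

Rieffel [R] defines a Riemannian metric on a finite-dimensional $C^*$-algebra $\mathcal A$ as a derivation $\partial$ into a bimodule with an $\mathcal A$-valued inner product. A faithful trace $\tau$ then gives the energy form $\mathcal E(a)=\tau(\langle\partial a,\partial a\rangle_{\mathcal A})$. For commutative $\mathcal A$ these are exactly the energy forms of resistance networks. His basic non-commutative examples come from commutators and from actions $\alpha$ of finite groups [R, Examples 2.4 and 2.5]:
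$$\mathcal E(a)=\sum_j\|[v_j,a]\|_2^2,\qquad\qquad \mathcal E(a)=\sum_{s\in G}c_s\|\alpha_s(a)-a\|_2^2 .$$
The energy form determines the Laplace operator, the metric on the state space, and the quotient networks studied in [R].

We ask how many terms are needed to approximate such a form multiplicatively. This question is not raised in [R]. For classical networks it is the spectral sparsification problem. For the second family it is the problem of Cayley sparsification.

### 1.2 Previously known results

**Graphs.** Following Benczúr–Karger [BK], Spielman–Teng [ST] and Spielman–Srivastava [SS], Batson, Spielman and Srivastava [BSS] obtained the optimal bound $O(n/\varepsilon^2)$.

**Matrix algebras.** De Carli Silva, Harvey and Sato [dCHS] showed that a sum of positive semidefinite $N\times N$ matrices has a sparsifier with $O(N/\varepsilon^2)$ terms. For forms on $M_n$ this gives $O(n^2/\varepsilon^2)$, although $n^2$ commutators always suffice exactly. I know of no earlier subquadratic bound for general networks on $M_n$. Lancien and Winter [LW] approximate quantum channels using about $n\log n$ Kraus operators, but their error is additive and does not control small energies multiplicatively.

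**Cayley graphs.** The known bounds on the number of generators are as follows.

| Class | Generators | Source |
|---|---|---|
| Complete graph on any $G$ | $O(\varepsilon^{-2}\log\lvert G\rvert)$ | Alon–Roichman [AR] |
| $G=\mathbb F_2^n$ | $\varepsilon^{-2}n\,\mathrm{polylog}\,n$ | Khanna–Putterman–Sudan [KPS] |
| Any $G$ | $O(\varepsilon^{-2}\log^4\lvert G\rvert)$ | Hsieh et al. [HLMPZ], Basu et al. [BKLM] |
| Abelian $G$ | $O(\varepsilon^{-2}\log\lvert G\rvert)$ | Basu–Kothari–Meka–Tudose [BKMT] |

The last result builds on the linear-size $\ell_1$ sparsifiers of Reis and Rothvoss [RR2]. Its proof uses the symmetry of the character group, which is special to abelian groups.

### 1.3 New results

**Theorem A.** *Let $P,Q\in M_n$, and let $\mathcal E_1,\dots,\mathcal E_m$ be forms on $M_n$ given by finite sums*
$$\mathcal E_j(a)=\sum_k\|P[v_{jk},a]Q\|_2^2,\qquad v_{jk}\in M_n .$$
*There are weights $w_j\ge0$, at most $Cn/\varepsilon^2$ of them non-zero, such that $\sum_j w_j\mathcal E_j\approx_\varepsilon\sum_j\mathcal E_j$.*

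To apply this to Rieffel's networks, embed $\mathcal A=\bigoplus_iM_{n_i}$ block-diagonally in $M_n$, where $n=\sum n_i$. Let $z_i$ be the minimal central projections of $\mathcal A$. Call an element of some block $z_iM_nz_l$ an *edge*. Rieffel's energy forms are exactly the sums $\sum_k\|[v_k,a]\|_2^2$ over finite families of edges (Lemma 5.1). When $\mathcal A=\mathbb C^n$, an edge is a multiple of a matrix unit $e_{xy}$, and it contributes $c\,|a(x)-a(y)|^2$.

**Corollary 1.** *Every energy form $\mathcal E$ on $\mathcal A$ has a reweighted subnetwork $\mathcal E'\approx_\varepsilon\mathcal E$ with at most $Cn/\varepsilon^2$ edges. The Laplace eigenvalues, the matrix amplifications and all quotient energy forms are preserved within factors $1\pm\varepsilon$. The energy metric on the state space is preserved within factors $(1\pm\varepsilon)^{-1/2}$.*

Theorem A also covers non-tracial states, a direction left aside in [R]. Call $\mathcal L$ a *generator* on $M_n$ if the maps $e^{-t\mathcal L}$, $t\ge 0$, are unital and completely positive. By [Li], this is equivalent to $\mathcal L(1)=0$ together with a representation
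$$\mathcal L(a)=K^*a+aK-\sum_kV_k^*aV_k. \tag{1}$$
The $V_k$ are the *jump operators*. For an invertible density matrix $\rho$, the generator is *$\rho$-KMS-symmetric* if it is self-adjoint for $\langle a,b\rangle_\rho=\operatorname{Tr}(a^*\rho^{1/2}b\rho^{1/2})$. The next statement uses the operator order of this inner product.

**Corollary 2.**

1. *If $\mathcal L=\sum_j\mathcal L_j$ and each $\mathcal L_j$ is a $\rho$-KMS-symmetric generator on $M_n$, then $\sum_j w_j\mathcal L_j\approx_\varepsilon\mathcal L$ for some weights $w_j\ge0$, at most $Cn/\varepsilon^2$ of them non-zero.*
2. *For every $\rho$-KMS-symmetric generator $\mathcal L$ on $M_n$ there is a $\rho$-KMS-symmetric generator $\mathcal L'\approx_\varepsilon\mathcal L$ with at most $Cn/\varepsilon^2$ jump operators.*

Now let $G$ be a non-trivial finite group with left regular representation $\lambda$. Put
$$X_s=\tfrac12\big(\lambda(s)+\lambda(s)^*\big),\qquad\Delta_s=1-X_s,\qquad L_w=\sum_{s\in G}w_s\Delta_s .$$
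Thus $L_w$ is the Laplacian of the Cayley graph with weights $w$.

**Theorem B.** *For every finite group $G$ and every $w\in\mathbb R_+^G$ there is $w'\in\mathbb R_+^G$ with*
$$\operatorname{supp}w'\subseteq\operatorname{supp}w,\qquad|\operatorname{supp}w'|\le C\varepsilon^{-2}\log|G|,\qquad L_{w'}\approx_\varepsilon L_w .$$

If $w$ is symmetric under $s\mapsto s^{-1}$, one can symmetrize $w'$ at the cost of doubling its support. Since $\lambda$ is faithful on the group $C^*$-algebra, the same inequalities hold in every unitary representation of $G$. In particular, one choice of $O(\varepsilon^{-2}\log|G|)$ conductances works in Rieffel's Example 2.5 for all trace-preserving actions at once. Taking $G=S_n$ gives the following.

**Corollary 3.** *Every weighted graph on $n$ vertices has a reweighted subgraph with $O(\varepsilon^{-2}n\log n)$ edges such that*
$$\sum w'_{xy}\big(1-\pi((x\,y))\big)\approx_\varepsilon\sum w_{xy}\big(1-\pi((x\,y))\big)$$
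*for every unitary representation $\pi$ of $S_n$.*

For the representation on $(\mathbb C^2)^{\otimes n}$, a bound $\tilde O(n/\varepsilon^2)$ is the quantum cut sparsification theorem of Basu, Brakensiek, Kothari and Putterman [BBKP]. Corollary 3 has a single logarithm and covers the full interchange process.

Section 6 shows that Theorems A and B are optimal up to the value of $C$. We make no attempt to optimize $C$.

### 1.4 Method and credits

Section 2 reduces sparsification to bounding a weighted version of the fat-shattering dimension of Kearns and Schapire [KS]. Section 3 bounds this dimension for matrix algebras, by writing the energy as an average of quadratic forms in only $2n$ variables. Section 4 bounds it for groups, by applying Schur multipliers to Gibbs states and summing relative entropies over all scales.

Sparsification by repeated partial colouring comes from [RR1]. The idea of deriving two-sided approximation from one-sided estimates on all coordinate subsets comes from [RR2], which uses volumes and determinants. Random linear objectives were used for partial colouring by Eldan and Singh [ES]. Lemma 4.2 is a version of the Ahlswede–Winter argument [AW].

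## 2. A characterization of sparsifiability

Let $I$ be a finite set and let $T\subseteq\mathbb R_+^I$ be a convex cone containing $0$. An *$\varepsilon$-sparsifier* of $w\in\mathbb R_+^I$ is a vector $w'\in\mathbb R_+^I$ with $\operatorname{supp}w'\subseteq\operatorname{supp}w$ and
$$|\langle w'-w,q\rangle|\le\varepsilon\langle w,q\rangle\qquad\text{for all }q\in T .$$
Its *size* is $|\operatorname{supp}w'|$.

For $J\subseteq I$ and $b\in(0,\infty)^J$, put
$$T(J,b)=\{(b_jq_j)_{j\in J}:q\in T\}\cap[0,1]^J .$$
For $\alpha>0$, say that $J$ is *$\alpha$-shattered via $b$* if for every $\xi\in\{\pm1\}^J$ there are $p,p'\in T(J,b)$ with
$$\xi_j(p_j-p'_j)\ge\alpha\qquad\text{for all }j\in J.$$
Define
$$\operatorname{sh}(T)=\sup\{\alpha^2|J| : J\text{ is }\alpha\text{-shattered via some }b\}.$$

This quantity does not increase when coordinates are deleted or multiplied by positive constants. Also $\operatorname{sh}(\overline T)=\operatorname{sh}(T)$: approximate the finitely many witnesses by elements of $T$, and decrease $b$ and $\alpha$ slightly.

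**Theorem C.**

1. *Every $w\in\mathbb R_+^I$ has an $\varepsilon$-sparsifier of size at most $2^{30}\operatorname{sh}(T)/\varepsilon^2$.*
2. *Conversely, if for every $\varepsilon\in(0,1)$ every $w\in\mathbb R_+^I$ has an $\varepsilon$-sparsifier of size at most $D/\varepsilon^2$, then $\operatorname{sh}(T)\le32D$.*

**Lemma 2.1.** *Let $|I|=m\ge1$, let $\operatorname{sh}(T)\le d$ with $d>0$, and put $\delta=128\sqrt{d/m}$. There is $x\in[-1,1]^I$, with at least $m/64$ coordinates equal to $-1$, such that $|\langle x,q\rangle|\le\delta\|q\|_1$ for all $q\in T$.*

*Proof.* We may assume that $T$ is closed. Put
$$T_1=\{q\in T:\|q\|_1\le1\},\qquad \mathcal K=\{x:|\langle x,q\rangle|\le\delta\text{ for all }q\in T_1\}.$$
The set $\mathcal K$ is closed, convex and symmetric, and it contains $[-\delta,\delta]^I$. By the bipolar theorem, its polar is $\mathcal K^\circ=\delta^{-1}\operatorname{conv}(T_1\cup-T_1)$.

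For each $\xi\in\{\pm1\}^I$, choose a maximizer $x=x(\xi)$ of $\langle\xi,x\rangle$ over $\mathcal K\cap[-1,1]^I$. Call $\xi$ *bad* if fewer than $m/32$ coordinates of $x(\xi)$ have modulus $1$. If some $\xi$ is not bad, then $x(\xi)$ or $-x(\xi)$ proves the lemma. We show that at most $2^{3m/4}$ sign vectors are bad.

Fix a bad $\xi$. Both $\mathcal K$ and the cube contain $0$ in their interiors. So the normal cone of their intersection at $x$ is the sum of their normal cones [Ro, Corollary 23.8.1]. Thus $\xi=z+y$, where

- $\langle z,\cdot\rangle$ attains its maximum over $\mathcal K$ at $x$;
- $y_j=0$ whenever $|x_j|<1$, and $\langle y,x\rangle\ge0$.

It follows that $\max_{\mathcal K}\langle z,\cdot\rangle=\langle z,x\rangle\le\langle\xi,x\rangle\le m$, so $z\in m\mathcal K^\circ$. Hence $z=q-q'$ with $q,q'\in T$ and $\|q+q'\|_1\le m/\delta$.

Let $B(\xi)$ be the set of $j$ with $|x_j|=1$ or $q_j+q'_j>32/\delta$. Then $|B(\xi)|\le m/16$, and
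$$q_j-q'_j=\xi_j,\qquad0\le q_j,q'_j\le32/\delta\qquad\text{for }j\notin B(\xi). \tag{2}$$

Put $N=\sum_{k\le m/16}\binom mk$. The binary entropy of $1/16$ is less than $0.34$, so $N\le2^{0.34m}$ and $N^22^{m/16}\le2^{3m/4}$.

Suppose that more than $2^{3m/4}$ vectors are bad. Then some set $B$ equals $B(\xi)$ for more than $N2^{m/16}$ of them. These vectors have more than $N$ distinct restrictions to $I\setminus B$. By the Sauer–Shelah lemma, there is $J\subseteq I\setminus B$ with $|J|>m/16$ on which they realize every sign pattern.

By (2), $J$ is $(\delta/32)$-shattered via $b\equiv\delta/32$. Therefore
$$\operatorname{sh}(T)>(\delta/32)^2\,m/16=d,$$
a contradiction. ∎

*Proof of Theorem C.* (1) If $T=\{0\}$, take $w'=0$. Otherwise some singleton is $1$-shattered, so $d:=\operatorname{sh}(T)\ge1$. Put $m_*=2^{30}d/\varepsilon^2$.

Suppose that the current weight $w$ has support size $m>m_*$. Apply Lemma 2.1 to the cone $\{(w_jq_j)_{j\in\operatorname{supp}w}:q\in T\}$, and replace $w_j$ by $w_j(1+x_j)$. The support size drops to at most $63m/64$. Each $\langle w,q\rangle$ is multiplied by a factor in $[1-\delta,1+\delta]$, where $\delta=128\sqrt{d/m}$.

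Repeat until the support size is at most $m_*$. Summing backwards from the last step, the errors satisfy
$$\sum_k\delta_k\le128\sqrt{d/m_*}\,\sum_{i\ge0}(63/64)^{i/2}\le2^{14}\sqrt{d/m_*}=\varepsilon/2 .$$
Hence $\prod(1-\delta_k)\ge1-\varepsilon$ and $\prod(1+\delta_k)\le e^{\varepsilon/2}\le1+\varepsilon$.

(2) Let $J\neq\emptyset$ be $\alpha$-shattered via $b$, so that $\alpha\le1$. Let $w$ be $b$ extended by zero, and take an $(\alpha/4)$-sparsifier $w'$ of size at most $16D/\alpha^2$. Write $w'_j=b_j(1+x_j)$ for $j\in J$. Choose signs with $\xi_jx_j=|x_j|$, and let $p,p'$ be witnesses for $\xi$. Then
$$\alpha\|x\|_1\le\langle x,p-p'\rangle\le\tfrac\alpha4\big(\|p\|_1+\|p'\|_1\big)\le\tfrac\alpha2|J| .$$
So at most $|J|/2$ of the $x_j$ equal $-1$, which gives $|J|/2\le16D/\alpha^2$. ∎

The proof of (1) is a randomized procedure, since a uniform $\xi$ is bad with probability at most $2^{-m/4}$. In the settings of Theorems A and B, each of its $O(\log|I|)$ steps is a semidefinite program.

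From now on $\xi$ is a vector of independent uniform signs. If $J$ is $\alpha$-shattered via $b$ and $U\subseteq J$, then
$$\alpha|U|\le2\,\mathbb E_\xi\sup_{p\in T(J,b)}\sum_{j\in U}\xi_jp_j. \tag{3}$$
Indeed, $\alpha|U|\le\sum_U\xi_jp_j+\sum_U(-\xi_j)p'_j$ for the witnesses $p,p'$, and $-\xi$ has the same law as $\xi$.

## 3. Proof of Theorem A

We first show that a random signed sum of positive matrices can be dominated using a coefficient vector of small Euclidean norm.

**Lemma 3.1.** *Let $B_1,\dots,B_m$ be positive semidefinite $d\times d$ matrices. There is a map $\xi\mapsto r(\xi)\in\mathbb R_+^m$ such that*
$$\sum_j\xi_jB_j\le\sum_jr_j(\xi)B_j\quad\text{for all }\xi,\qquad\qquad\mathbb E\|r(\xi)\|_2^2\le9d .$$

*Proof.* If all $B_j$ vanish, take $r=0$. Otherwise, by restricting to the range of $\sum B_j$, we may assume that this sum is invertible.

For $v\in\mathbb R^m_+$ put $\Phi(v)=\log\det\sum v_jB_j$. Let $u$ maximize $\Phi$ on $\{v\in\mathbb R_+^m:\|v\|_2\le\sqrt d\}$. By homogeneity,
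$$\Phi(v)\le\Phi(u)+d\log\big(\|v\|_2/\sqrt d\big)\qquad\text{for }0\ne v\in\mathbb R_+^m. \tag{4}$$

Start from the positive definite matrix $S_0=\sum u_jB_j$. For $j=1,\dots,m$ define
$$C_j=S_{j-1}^{-1/2}B_jS_{j-1}^{-1/2},\qquad t_j=\min(1,\|C_j\|),\qquad S_j=S_{j-1}+(t_j-\xi_j)B_j ,$$
where $\|\cdot\|$ is the operator norm. Either $t_j=1$ or $\|C_j\|<1$, and in both cases $S_j$ is positive definite. Note that $C_j$ and $t_j$ depend only on $\xi_1,\dots,\xi_{j-1}$.

Averaging over $\xi_j$ gives
$$\mathbb E_{\xi_j}\log\det S_j-\log\det S_{j-1}=\tfrac12\sum_c\log\big((1+t_jc)^2-c^2\big),$$
where $c$ runs over the eigenvalues of $C_j$. We claim that this is at least $t_j^2/2$.

- If $t_j=1$, each argument of the logarithm is $1+2c\ge1$. The largest is at least $3>e$.
- If $t_j<1$, then $c\le t_j$, so each argument is at least $1$. The eigenvalue $c=t_j$ gives $1+t_j^2+t_j^4\ge e^{t_j^2}$.

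This proves the claim.

Put $R^2=\mathbb E\|t\|_2^2$. We have $\mathbb ES_m=\sum(u_j+\mathbb Et_j)B_j$ and $\|\mathbb Et\|_2\le R$. Concavity of $\log\det$ and (4) give
$$\tfrac12R^2\le\mathbb E\log\det S_m-\Phi(u)\le\Phi(u+\mathbb Et)-\Phi(u)\le d\log\big(1+R/\sqrt d\big)\le R\sqrt d .$$
So $R\le2\sqrt d$. Take $r=u+t$. Then $(\mathbb E\|r\|_2^2)^{1/2}\le3\sqrt d$, and $\sum(r_j-\xi_j)B_j=S_m\ge0$. ∎

Applying this lemma directly to the forms $\mathcal E_j$ would cost $d=n^2$. The next argument applies it in dimension $2n$ instead.

**Proposition 3.2.** *In the setting of Theorem A, let $T$ be the convex cone generated by the vectors $(\mathcal E_j(a))_j$, $a\in M_n$. Then $\operatorname{sh}(T)\le288n$.*

*Proof.* Let $\omega=(\eta,\zeta)$ be a pair of independent standard complex Gaussian vectors in $\mathbb C^n$. For every $Y\in M_n$,
$$\mathbb E|\eta^*Y\zeta|^2=\|Y\|_2^2,\qquad\mathbb E|\eta^*Y\zeta|^4=2\,\mathbb E\|Y\zeta\|_2^4\le4\|Y\|_2^4. \tag{5}$$

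The key identity is
$$\eta^*P[v,a]Q\zeta=(\eta^*Pv)(aQ\zeta)-(\eta^*Pa)(vQ\zeta).$$
For fixed $\omega$ and $v$, the right side is a linear function of the vector
$$z_\omega(a)=\big(aQ\zeta,\ (\eta^*Pa)^{\mathsf T}\big)\in\mathbb C^{2n},$$
and this vector does not depend on $v$. So there are positive semidefinite $2n\times2n$ matrices $B_j(\omega)$, continuous in $\omega$ and independent of $a$, with
$$\sum_k|\eta^*P[v_{jk},a]Q\zeta|^2=z_\omega(a)^*B_j(\omega)z_\omega(a).$$

Let $J$ be $\alpha$-shattered via $b$. For a positive semidefinite $2n\times 2n$ matrix $Z$, put $y_\omega(Z)=(b_j\operatorname{Tr}B_j(\omega)Z)_{j\in J}$. Define
$$W(\omega,\xi)=\sup_{Z\ge0}\frac{\langle\xi,y_\omega(Z)\rangle}{\max(1,\|y_\omega(Z)\|_2)}\ \ge0 .$$
This is lower semicontinuous in $\omega$, hence measurable. By scaling $Z$,
$$\langle\xi,y_\omega(Z)\rangle\le W(\omega,\xi)\|y_\omega(Z)\|_2\qquad\text{for all }Z\ge0 .$$
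Lemma 3.1, applied to the matrices $b_jB_j(\omega)$, gives $W(\omega,\xi)\le\|r(\xi)\|_2$. Thus $\mathbb E_\xi W(\omega,\xi)^2\le18n$ for every $\omega$.

Now take $p\in T(J,b)$. Write $p_j=b_j\sum_i\mathcal E_j(a_i)$ for a finite family $(a_i)$, and set
$$p(\omega)=y_\omega\Big(\sum_iz_\omega(a_i)z_\omega(a_i)^*\Big).$$
By (5) and the triangle inequality in $L^2$, we have $\mathbb E_\omega p_j(\omega)=p_j$ and $(\mathbb E_\omega p_j(\omega)^2)^{1/2}\le2p_j\le2$. The Cauchy–Schwarz inequality gives
$$\langle\xi,p\rangle=\mathbb E_\omega\langle\xi,p(\omega)\rangle\le\mathbb E_\omega\big[W(\omega,\xi)\|p(\omega)\|_2\big]\le2\sqrt{|J|}\,\big(\mathbb E_\omega W(\omega,\xi)^2\big)^{1/2}.$$
The last expression does not depend on $p$. Taking the supremum over $p$ and averaging over $\xi$, we obtain
$$\mathbb E_\xi\sup_{p\in T(J,b)}\langle\xi,p\rangle\le2\sqrt{18n|J|}.$$
By (3) with $U=J$, it follows that $\alpha^2|J|\le288n$. ∎

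Theorem A follows from Proposition 3.2 and Theorem C(1), applied to $w=(1,\dots,1)$. ∎

## 4. Proof of Theorem B

For density matrices write $S(\rho)=-\operatorname{Tr}\rho\log\rho$ and $D(\rho\|\sigma)=\operatorname{Tr}\rho(\log\rho-\log\sigma)$. We use four standard facts. See [Ca] for the first three and [SB, Lemma 26.9] for the fourth.

- **(F1)** A unital, trace-preserving, completely positive map does not decrease $S$.
- **(F2)** (Gibbs variational inequality.) For Hermitian $Y$ and invertible $\sigma$, we have $\operatorname{Tr}\rho Y\le D(\rho\|\sigma)+\log\operatorname{Tr}e^{\log\sigma+Y}$.
- **(F3)** (Golden–Thompson.) For Hermitian $A,B$, we have $\operatorname{Tr}e^{A+B}\le\operatorname{Tr}e^Ae^B$.
- **(F4)** (Contraction principle.) Let $\mathcal Y\subset\mathbb R^U$ be bounded, and let each $f_s$ be $\gamma$-Lipschitz on the $s$-th coordinate projection of $\mathcal Y$. Then $\mathbb E\sup_{y\in\mathcal Y}\sum_s\xi_sf_s(y_s)\le\gamma\,\mathbb E\sup_{y\in\mathcal Y}\sum_s\xi_sy_s$.

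The relevant cone is
$$T=\big\{\psi\in\mathbb R_+^G:\ \psi(s)=\operatorname{Tr}(Z\Delta_s)\text{ for some }Z\ge0\big\}.$$
An $\varepsilon$-sparsifier $w'$ of $w$ for this cone satisfies $L_{w'}\approx_\varepsilon L_w$. By Theorem C, it suffices to prove that $\operatorname{sh}(T)=O(\log|G|)$.

Let $\mathcal P$ be the set of functions $\varphi:G\to\mathbb R$ such that $K_\varphi=(\varphi(xy^{-1}))_{x,y\in G}$ is a symmetric positive semidefinite matrix with unit diagonal. Such functions satisfy $|\varphi|\le1$.

We need Schoenberg's observation that
$$e^{-\beta\psi}\in\mathcal P\qquad\text{for }\psi\in T,\ \beta\ge0. \tag{6}$$
To see this, write $\psi=\operatorname{Tr}Z-\varphi_0$, where $\varphi_0(s)=\operatorname{Re}\operatorname{Tr}Z\lambda(s)$. The matrix $(\varphi_0(xy^{-1}))_{x,y}$ is the real part of a Gram matrix, so it is positive semidefinite. Now expand $e^{\beta\varphi_0}$ in a power series and apply the Schur product theorem. The diagonal condition holds because $\psi$ vanishes at the identity.

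For $\varphi\in\mathcal P$, let $\mathcal M_\varphi$ be entrywise multiplication by $K_\varphi$. This map is unital, trace-preserving, completely positive, and symmetric for the trace pairing. Since $\lambda(s)_{xy}=\mathbf 1[xy^{-1}=s]$, we have $\mathcal M_\varphi(X_s)=\varphi(s)X_s$. Therefore every density matrix $\sigma$ satisfies
$$\operatorname{Tr}\big(\mathcal M_\varphi(\sigma)X_s\big)=\varphi(s)\operatorname{Tr}(\sigma X_s). \tag{7}$$

**Lemma 4.1.** *Let $H=\sum_sh_s\Delta_s$ with $h_s\ge0$, and let $\sigma=e^{-H}/\operatorname{Tr}e^{-H}$. For every $\varphi\in\mathcal P$,*
$$D\big(\mathcal M_\varphi(\sigma)\,\|\,\sigma\big)\le\sum_sh_s\big(1-\varphi(s)\big).$$

*Proof.* Put $\rho=\mathcal M_\varphi(\sigma)$. Since $\log\sigma$ differs from $-H$ by a scalar,
$$D(\rho\|\sigma)=S(\sigma)-S(\rho)+\operatorname{Tr}(\rho-\sigma)H .$$
By (F1), $S(\sigma)\le S(\rho)$. By (7), $\operatorname{Tr}(\rho-\sigma)H=\sum_sh_s(1-\varphi(s))\operatorname{Tr}(\sigma X_s)$. Finally, $\operatorname{Tr}(\sigma X_s)\le1$. ∎

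**Lemma 4.2.** *For an invertible density matrix $\sigma$, a set $U\subseteq G$ and a number $D_0\ge0$,*
$$\mathbb E\sup\Big\{\sum_{s\in U}\xi_s\operatorname{Tr}(\rho X_s):\ D(\rho\|\sigma)\le D_0\Big\}\le\sqrt{2|U|D_0}.$$

*Proof.* Let $u>0$. By (F3) and $\|X_s\|\le1$, every Hermitian $A$ satisfies
$$\mathbb E_{\xi_s}\operatorname{Tr}e^{A+u\xi_sX_s}\le\operatorname{Tr}\big(e^A\cosh(uX_s)\big)\le e^{u^2/2}\operatorname{Tr}e^A .$$
Applying this to one sign at a time gives
$$\mathbb E\operatorname{Tr}\exp\Big(\log\sigma+u\sum_{s\in U}\xi_sX_s\Big)\le e^{u^2|U|/2}.$$
By (F2) and Jensen's inequality, the expectation in the lemma is at most $D_0/u+u|U|/2$. Take the infimum over $u$. ∎

**Proposition 4.3.** $\operatorname{sh}(T)\le2^{19}\log|G|$.

*Proof.* Let $J\subseteq G$ be non-empty and $\alpha$-shattered via $b$. Put $m=|J|$, $\Lambda=\log|G|$ and $\kappa=8\Lambda/m$. Split $J$ by the size of the weights:
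$$J_i=\{s\in J:4^i\le b_s<4^{i+1}\},\qquad m_i=|J_i|,\qquad i\in\mathbb Z .$$
Define one Hamiltonian, and one Gibbs state for each scale:
$$H=\kappa\sum_l2^l\sum_{s\in J_l}\Delta_s,\qquad\sigma_i=\frac{e^{-2^{-i}H}}{\operatorname{Tr}e^{-2^{-i}H}},\qquad\theta_i(s)=\operatorname{Tr}(\sigma_iX_s).$$
The coefficients of $H$ grow like the square roots of the weights $b_s$. This choice makes the interaction between scales decay in both directions in Step 2.

*Step 1: at least half of the generators satisfy $\theta_i(s)\ge1/2$ at their own scale.*

The function $F(t)=\log\operatorname{Tr}e^{-tH}$ is convex and non-increasing on $[0,\infty)$, with $F(0)=\Lambda$. It is non-negative, because $H$ annihilates the constant vector. For $t=2^{-i}$, convexity gives
$$\kappa\sum_{s\in J_i}\big(1-\theta_i(s)\big)\le t\operatorname{Tr}(\sigma_iH)=-tF'(t)\le2\big(F(t/2)-F(t)\big).$$
The right side telescopes in $i$. Hence
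$$\sum_i\sum_{s\in J_i}\big(1-\theta_i(s)\big)\le2\Lambda/\kappa=m/4 .$$
Put $U_i=\{s\in J_i:\theta_i(s)\ge1/2\}$ and $U=\bigcup_iU_i$. All terms in the last sum are non-negative, so $|U|\ge m/2$.

*Step 2: the total entropy over all scales is $O(\Lambda)$.*

Let
$$\Psi=\{\psi\in T:\ b_s\psi(s)\le1\text{ for all }s\in J\}.$$
For $\psi\in\Psi$ put $\varphi_i=e^{-4^i\psi}$, which lies in $\mathcal P$ by (6), and put $\rho_i^\psi=\mathcal M_{\varphi_i}(\sigma_i)$.

If $s\in J_l$, then $\psi(s)\le4^{-l}$, so $1-\varphi_i(s)\le\min(1,4^{i-l})$. Lemma 4.1, applied to $2^{-i}H$, gives
$$D(\rho_i^\psi\|\sigma_i)\le\kappa\sum_lm_l\,2^{l-i}\min(1,4^{i-l})=\kappa\sum_lm_l\,2^{-|i-l|}=:D_i .$$
The numbers $D_i$ do not depend on $\psi$, and
$$\sum_iD_i=3\kappa m=24\Lambda .$$

*Step 3: recovering $\psi$.*

For $s\in U_i$ and $\psi\in\Psi$, equation (7) gives
$$y_s:=\operatorname{Tr}(\rho_i^\psi X_s)=\theta_i(s)\,e^{-4^i\psi(s)}\ge\frac1{2e}.$$
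Therefore $b_s\psi(s)=f_s(y_s)$, where
$$f_s(y)=b_s4^{-i}\big(\log\theta_i(s)-\log y\big).$$
The function $f_s$ does not depend on $\psi$, and it is $8e$-Lipschitz on $[1/(2e),\infty)$. By (F4), Step 2 and Lemma 4.2,
$$\mathbb E\sup_{\psi\in\Psi}\sum_{s\in U_i}\xi_sb_s\psi(s)\le8e\sqrt{2m_iD_i}.$$
Sum over $i$ and apply the Cauchy–Schwarz inequality:
$$\mathbb E\sup_{\psi\in\Psi}\sum_{s\in U}\xi_sb_s\psi(s)\le8e\sqrt{48m\Lambda}.$$
Now (3) gives $\alpha m/2\le16e\sqrt{48m\Lambda}$. Hence
$$\alpha^2m\le1024\cdot48\,e^2\Lambda<2^{19}\Lambda .\qquad∎$$

Theorem B follows from Proposition 4.3 and Theorem C(1). Corollary 3 follows because $\log n!\le n\log n$. ∎

## 5. Proofs of Corollaries 1 and 2

**Lemma 5.1.** *Fix a faithful trace $\tau$ on $\mathcal A=\bigoplus_iM_{n_i}\subseteq M_n$. The energy forms of Riemannian metrics on $\mathcal A$ are exactly the forms $\sum_k\|[v_k,a]\|_2^2$, where $(v_k)$ is a finite family of edges.*

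*Proof.* Let $\Omega$ be the bimodule of a Riemannian metric. With the inner product $\tau(\langle\cdot,\cdot\rangle_{\mathcal A})$, it is a finite-dimensional unital $*$-representation of $\mathcal A\otimes\mathcal A^{\mathrm{op}}$ [R, Section 4]. So it is an orthogonal sum of irreducible bimodules. Each of these is unitarily isomorphic to a block $z_iM_nz_l$ with the Hilbert–Schmidt norm.

Put $v=\int\partial(u)u^*\,du$, integrating against Haar probability measure on the unitary group of $\mathcal A$. The Leibniz rule and invariance of the measure give $\partial a=va-av$ for unitary $a$, and hence for all $a$. The components of $v$ in the irreducible summands are the required edges.

Conversely, write $\tau=c_l\operatorname{Tr}$ on the $l$-th block of $\mathcal A$. Give $z_iM_nz_l$ the inner product $\langle x,y\rangle_{\mathcal A}=c_l^{-1}x^*y$. Take the direct sum of one such bimodule for each edge, put $\partial a=([v_k,a])_k$, and restrict to the sub-bimodule generated by the range of $\partial$. This is a Riemannian metric with the stated energy form. ∎

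*Proof of Corollary 1.* Apply Theorem A with $P=Q=1$ and one edge in each form $\mathcal E_j$. Then restrict to $\mathcal A$. The surviving edges $\sqrt{w_j}\,v_j$ define $\mathcal E'$.

The statement on eigenvalues is the min–max principle. The remaining objects are defined as follows [R, Sections 5, 6 and 12]:

- the amplification is $\sum_{i,j}\mathcal E(a_{ij})$;
- the quotient under a surjective $*$-homomorphism $\pi$ is $\inf\{\mathcal E(a):\pi(a)=b\}$;
- the energy metric is $\sup\{|\mu(a)-\nu(a)|:\mathcal E(a)\le1\}$.

Each is monotone and homogeneous in $\mathcal E$, which gives the stated factors. ∎

If $\mathcal E$ is real, meaning $\mathcal E(a^*)=\mathcal E(a)$, then $\frac12(\mathcal E'(a)+\mathcal E'(a^*))$ is a real approximation with at most twice as many edges.

*Proof of Corollary 2.* (1) Vernooij and Wirth [VW, Theorem 2.5] proved that for every $\rho$-KMS-symmetric generator $\mathcal L_j$ on $M_n$ there are finitely many $v_{jk}\in M_n$ with
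$$\langle a,\mathcal L_j(a)\rangle_\rho=\sum_k\big\|\rho^{1/4}[v_{jk},a]\rho^{1/4}\big\|_2^2 .$$
Apply Theorem A with $P=Q=\rho^{1/4}$.

(2) By part (1), it suffices to write $\mathcal L$ as a sum of $\rho$-KMS-symmetric generators with one jump operator each.

Put $\Gamma(a)=\rho^{1/4}a\rho^{1/4}$. Conjugation by $\Gamma$ or $\Gamma^{-1}$ preserves the shape of equation (1) and the number of jump operators. The map $\tilde{\mathcal L}=\Gamma\mathcal L\Gamma^{-1}$ is self-adjoint for the Hilbert–Schmidt inner product and annihilates $\rho^{1/2}$.

Average the representation of $\tilde{\mathcal L}$ with its adjoint, and split each jump operator into real and imaginary parts. This gives
$$\tilde{\mathcal L}(x)=gx+xg-\sum_jh_jxh_j$$
with $g$ and all $h_j$ Hermitian.

The map $y\mapsto y\rho^{1/2}+\rho^{1/2}y$ is a bijection on Hermitian matrices. Let $g_j$ be the preimage of $h_j\rho^{1/2}h_j$. Since $\tilde{\mathcal L}(\rho^{1/2})=0$, we have $g=\sum_jg_j$.

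The maps $\tilde{\mathcal L}_j(x)=g_jx+xg_j-h_jxh_j$ are self-adjoint, annihilate $\rho^{1/2}$, and sum to $\tilde{\mathcal L}$. So the maps $\Gamma^{-1}\tilde{\mathcal L}_j\Gamma$ are $\rho$-KMS-symmetric generators with one jump operator each, and they sum to $\mathcal L$. ∎

## 6. Optimality

The lower bound $\Omega(n/\varepsilon^2)$ for cut sparsifiers is known [AKW]. We include a short proof of the form we need.

**Proposition 6.1.** *Let $\varepsilon\le1/4$ and $n\ge\varepsilon^{-2}$. There is an instance of Theorem A on $M_n$, and an instance of Theorem B on $G=\mathbb F_2^n$, for which every sparsifier has at least $n/(192\varepsilon^2)$ terms.*

*Proof.* Put $k=\lfloor1/(12\varepsilon^2)\rfloor$, so that $k\ge1/(24\varepsilon^2)$. Take the graph on $n$ vertices formed by $\lfloor n/2k\rfloor$ disjoint copies of $K_{k,k}$, with any remaining vertices isolated.

For Theorem A, represent the edge $\{i,j\}$ by the matrix unit $e_{ij}$ and test on diagonal projections. For Theorem B, represent it by the generator $e_i+e_j$ and test on characters. In both cases, a sparsifier preserves every cut of the graph within a factor $1\pm\varepsilon$.

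Consider one copy of $K_{k,k}$, with new weights $1+x_{ij}$. For $u,v\in\{\pm1\}^k$, the cuts given by $(u,v)$ and $(u,-v)$ yield
$$\Big|\sum_{i,j}x_{ij}(1\mp u_iv_j)\Big|\le\varepsilon\sum_{i,j}(1\mp u_iv_j).$$
Hence $|\sum_{i,j}x_{ij}u_iv_j|\le\varepsilon k^2$.

Let $d_i$ be the number of deleted edges at the left vertex $i$. Choose $v$ uniformly and $u$ optimally. Khintchine's inequality gives
$$\varepsilon k^2\ge\sum_i\mathbb E\Big|\sum_jx_{ij}v_j\Big|\ge\sum_i\sqrt{d_i/3}\ge\frac1{\sqrt{3k}}\sum_id_i .$$
So at most $\varepsilon\sqrt{3k}\,k^2\le k^2/2$ edges of this copy are deleted. In total at least $\frac n{4k}\cdot\frac{k^2}2\ge n/(192\varepsilon^2)$ edges remain. ∎

On $M_n$, a linear number of edges is needed even if the approximating network may use entirely new ones.

**Proposition 6.2.** *Let $\mathcal E(a)=\sum_{j=2}^n\|[e_{1j}+e_{j1},a]\|_2^2$. If $\mathcal E'(a)=\sum_{k=1}^r\|[u_k,a]\|_2^2$ satisfies $\mathcal E'\approx_\varepsilon\mathcal E$ for some $u_k\in M_n$, then*
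$$r\ge\frac{1-\varepsilon}{1+\varepsilon}\cdot\frac{n-1}2 .$$

*Proof.* For Hermitian $a$ we have $\mathcal E'(a)=\sum_{k=1}^{2r}\|[h_k,a]\|_2^2$, where the $h_k$ are the real and imaginary parts of the $u_k$. For Hermitian $h$ and a unit vector $z$,
$$\|[h,zz^*]\|_2^2=2\|(1-zz^*)hz\|_2^2 .$$

Put $y_k=(1-e_{11})h_ke_1$ and $Y=\sum_ky_ky_k^*$. Then $\mathcal E'(e_{11})=2\operatorname{Tr}Y$ and $\mathcal E(e_{11})=2(n-1)$. So $\operatorname{Tr}Y\ge(1-\varepsilon)(n-1)$.

For a unit vector $z\perp e_1$ we have $\mathcal E'(zz^*)\ge2z^*Yz$ and $\mathcal E(zz^*)=2$. Since $Ye_1=0$, this gives $\|Y\|\le1+\varepsilon$. Therefore $2r\ge\operatorname{rank}Y\ge\operatorname{Tr}Y/(1+\varepsilon)$. ∎

## References

[AKW] A. Andoni, R. Krauthgamer, D. Woodruff, *The sketching complexity of graph cuts*, preprint, 2014.

[AR] N. Alon, Y. Roichman, *Random Cayley graphs and expanders*, Random Structures Algorithms 5 (1994).

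[AW] R. Ahlswede, A. Winter, *Strong converse for identification via quantum channels*, IEEE Trans. Inform. Theory 48 (2002).

[BBKP] A. Basu, J. Brakensiek, P. K. Kothari, A. Putterman, *Quantum cut sparsifiers*, arXiv:2606.09728.

[BK] A. Benczúr, D. Karger, *Approximating s-t minimum cuts in $\tilde O(n^2)$ time*, STOC 1996.

[BKLM] A. Basu, P. K. Kothari, Y. P. Liu, R. Meka, *Sparsifying sums of positive semidefinite matrices*, SODA 2026; arXiv:2508.08169.

[BKMT] A. Basu, P. K. Kothari, R. Meka, S. Tudose, *Optimal sparsifiers for abelian Cayley graphs*, arXiv:2607.08261.

[BSS] J. Batson, D. Spielman, N. Srivastava, *Twice-Ramanujan sparsifiers*, SIAM J. Comput. 41 (2012).

[Ca] E. Carlen, *Trace inequalities and quantum entropy: an introductory course*, Contemp. Math. 529 (2010).

[dCHS] M. de Carli Silva, N. Harvey, C. Sato, *Sparse sums of positive semidefinite matrices*, ACM Trans. Algorithms 12 (2016).

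[ES] R. Eldan, M. Singh, *Efficient algorithms for discrepancy minimization in convex sets*, Random Structures Algorithms 53 (2018).

[HLMPZ] J.-T. Hsieh, D. Z. Lee, S. Mohanty, A. Putterman, R. Y. Zhang, *Sparsifying Cayley graphs on every group*, SODA 2026.

[KPS] S. Khanna, A. Putterman, M. Sudan, *Code sparsification and its applications*, SODA 2024.

[KS] M. Kearns, R. Schapire, *Efficient distribution-free learning of probabilistic concepts*, J. Comput. System Sci. 48 (1994).

[Li] G. Lindblad, *On the generators of quantum dynamical semigroups*, Comm. Math. Phys. 48 (1976).

[LW] C. Lancien, A. Winter, *Approximating quantum channels by completely positive maps with small Kraus rank*, Quantum 8 (2024).

[R] M. A. Rieffel, *Non-commutative resistance networks*, SIGMA 10 (2014), 064; arXiv:1401.4622.

[Ro] R. T. Rockafellar, *Convex Analysis*, Princeton University Press, 1970.

[RR1] V. Reis, T. Rothvoss, *Linear size sparsifier and the geometry of the operator norm ball*, SODA 2020.

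[RR2] V. Reis, T. Rothvoss, *Linear-size $\ell_1$ sparsifiers*, arXiv:2606.28147.

[SB] S. Shalev-Shwartz, S. Ben-David, *Understanding Machine Learning*, Cambridge University Press, 2014.

[SS] D. Spielman, N. Srivastava, *Graph sparsification by effective resistances*, SIAM J. Comput. 40 (2011).

[ST] D. Spielman, S.-H. Teng, *Spectral sparsification of graphs*, SIAM J. Comput. 40 (2011).

[VW] M. Vernooij, M. Wirth, *Derivations and KMS-symmetric quantum Markov semigroups*, Comm. Math. Phys. 403 (2023); arXiv:2303.15949.
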